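\documentclass[nofootinbib,twocolumn,amsmath,amssymb]{revtex4}
\usepackage{hyperref}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\mbb}{\mathbb}
\newcommand{\MW}{{\rm MW}}
\newcommand{\rk}{{\rm rk}\,}

\begin{document}

\title{Joint Geometric Bounds on the 1-Form and the Abelian Gauge Sectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\vskip 3mm\noindent
We bound the discrete 1-form gauge symmetry $\Gamma$ of a six-dimensional F-theory vacuum together with the number $r$ of its $U(1)$ factors, that is, the full Mordell-Weil group $\mbb Z^r\oplus\Gamma$ of an elliptic Calabi-Yau three-fold. The known list of viable groups $\Gamma$ shrinks as $r$ grows: $|\Gamma|\leq4$ once $r\geq2$, $|\Gamma|\leq2$ once $r\geq8$, and $\Gamma$ is trivial once $r\geq11$. No vacuum has $r\geq17$. This proves the conjectured bound $r\leq16$ and improves the best previous bounds, $18$ with tensor multiplets and $28$ without. For vacua with tensor multiplets, the key step compares the area of a Shimura curve with a coefficient of an Eisenstein series. For those without, we derive sum rules for the singularities in a pencil of elliptic surfaces. We also show that the list of groups $\Gamma$ holds for elliptic Calabi-Yau manifolds of every dimension above two, and that $|\Gamma|\geq5$ forbids all geometric $U(1)$ factors in four-dimensional vacua.
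\end{abstract}

\maketitle

\section{Introduction and Summary}

The global form of a gauge group can be described in terms of 1-form symmetries~\cite{GKSW}. A subgroup $\Gamma$ of the center of a simply-connected group $\hat G$ that acts trivially on all states defines such a symmetry. In a theory of gravity it is expected to be gauged~\cite{BS}, so that the non-abelian gauge group is $\hat G/\Gamma$. Which groups $\Gamma$ can arise is thus a basic question for the swampland program.

In F-theory on an elliptic Calabi-Yau manifold $Y$, the group $\Gamma$ and the number $r$ of $U(1)$ gauge factors are the two parts of the Mordell-Weil group~\cite{AM,MMTW},\footnote{As in~\cite{LO}, $\Gamma$ is the part of the center quotient that lies purely in the non-abelian sector.}
\beq
\MW(Y)=\mbb Z^r\oplus\Gamma\,.
\eeq
For six-dimensional vacua, Hajouji and Oehlmann~\cite{HO} and Lee and Oehlmann~\cite{LO} restricted $\Gamma$ to the list
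\beq\label{list}
\mbb Z_m~(m\leq6)\,,\quad \mbb Z_2\times\mbb Z_2\,,\quad\mbb Z_2\times\mbb Z_4\,,\quad\mbb Z_3\times\mbb Z_3\,.
\eeq
Each of these groups has a Weierstrass realization~\cite{AM}, so a stronger constraint on $\Gamma$ has to involve the rest of the gauge sector.

In this note we derive such a constraint. For every 6d F-theory vacuum with $T$ tensor multiplets, we prove that $r$ is at most the number given in the following table:
\beq\label{table}\renewcommand{\arraystretch}{1.3}
\begin{array}{|c||c|c|}\hline
\Gamma & T\geq1 & T=0\\ \hline\hline
\text{trivial} & ~16~(18)~ & ~16~(28)~\\ \hline
\mbb Z_2 & 9~(10) & 10~(16)\\ \hline
\mbb Z_3,~\mbb Z_2\times\mbb Z_2 & 5~(6) & 7~(10)\\ \hline
\mbb Z_4 & 3~(4) & 5~(7)\\ \hline
~\mbb Z_5,~\mbb Z_6,~\mbb Z_2\times\mbb Z_4,~\mbb Z_3\times\mbb Z_3~ & 1~(2) & 1~(4)\\ \hline
\end{array}
\eeq
The numbers in parentheses are what one obtains by restricting the fibration to a single elliptic surface, which is the method of~\cite{LO,GMPSW,Lee}. The bound $r\leq1$ in the last row is attained for each of the four groups. The table implies in particular that
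\beq\label{16}
\rk\MW(Y)\leq16
\eeq
for every elliptic Calabi-Yau three-fold.

The inequality~\eqref{16} was proposed for $T\geq1$ by Lee and Weigand~\cite{LW} on the basis of a heterotic worldsheet argument. It is discussed as a conjecture in~\cite{LO}, where $r\leq18$ is derived for $T\geq1$ and left open for $T=0$. Grassi, Miranda, Paranjape, Srinivas and Weigand~\cite{GMPSW} have since proved $r\leq28$ for $T=0$, as well as $r\leq 10$ for $T\geq1$ and non-trivial $\Gamma$. The values $18$ and $28$ are also those of the recent survey~\cite{Lee}. The largest known rank is $12$, due to Burek~\cite{Burek}, following the rank-$10$ examples of~\cite{GW}.

The improvement comes from following the restricted surface as it moves in a one-parameter family. After fixing the setting in section~\ref{sec:review}, we derive~\eqref{table} in section~\ref{sec:F}. The last row follows from the inequality
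\beq\label{h30}
r\leq h^{3,0}(Y)\qquad\text{if}\quad|\Gamma|\geq5\,,
\eeq
which we prove in every dimension. For $T\geq1$ the main task is to exclude $r=17$. For $T=0$ we turn a moment argument of Park and Taylor~\cite{PT} into a statement of geometry that allows for non-abelian factors and non-generic matter points. Section~\ref{sec:phys} compares the derivation with supergravity, and section~\ref{sec:App} discusses sharpness and lower-dimensional vacua. The three longer proofs are given in the appendices.

\section{Background and Review}\label{sec:review}

\subsection{Elliptic Three-folds}

We work over $\mbb C$. By a 6d F-theory vacuum we mean a Weierstrass model
\beq
X:\quad y^2=x^3+fx+g
\eeq
over a smooth projective rational surface $B_2$, with $f\in H^0(\bar K_{B_2}^{\otimes4})$, $g\in H^0(\bar K_{B_2}^{\otimes6})$ and $\Delta=4f^3+27g^2\not\equiv0$, such that a projective resolution $Y$ of $X$ carries a non-zero holomorphic 3-form. We set $T=h^{1,1}(B_2)-1$.

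Since $\omega_X$ is trivial, the last condition says that $X$ has canonical singularities. These are rational~\cite{KM}, so that
\beq\label{hodge}
h^{1,0}(Y)=h^{2,0}(Y)=0\,,\qquad h^{3,0}(Y)=1\,.
\eeq
We do not require a crepant resolution, and the $j$-invariant may be constant.

Every elliptic Calabi-Yau three-fold with a rational section is birational to such a model, or to one over an Enriques surface~\cite{Grassi,Gross}. In the latter case the fibration becomes constant on the K3 cover and $\MW=\mbb Z_2\times\mbb Z_2$, so there is nothing to prove. The group $\MW(Y)$ depends only on the generic fiber.

\subsection{Elliptic Surfaces}

Let $S\to\mbb P^1$ be a relatively minimal elliptic surface with zero section $O$, fiber $F$ and $\chi=\chi(\mathcal O_S)>0$. We use the standard theory as presented in~\cite{SS}. The fiber components that miss $O$ generate an ADE root system $\Phi_0$, whose rank we denote by $\varrho$. One has $b_2(S)=12\chi-2$, and the Shioda-Tate formula reads
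\beq\label{ST}
\rk\MW(S)+\varrho=\rk{\rm NS}(S)-2\leq10\chi-2\,.
\eeq

Torsion forces reducible fibers (cf.~\cite{Cox}). If $\Gamma\subseteq\MW(S)$, then
\beq\label{cost}
\varrho\geq\chi\, d(\Gamma)\,,\qquad
\begin{array}{|c||c|c|c|c|c|}\hline
\Gamma&1&\mbb Z_2&\mbb Z_3&\mbb Z_2^2&\mbb Z_4\\ \hline
d&0&4&6&6&7\\ \hline
\end{array}\,.
\eeq
Indeed, a torsion section $P\neq O$ has height zero, so its local height corrections obey $\sum_vc_v(P)\geq2\chi$. The non-zero values of $c_v$ are $i(n-i)/n$ for $A_{n-1}$, $1$ or $n/4$ for $D_n$, $4/3$ for $E_6$ and $3/2$ for $E_7$. By inspection, the rank of the fiber at $v$ is at least
\begin{gather*}
2c_v(P)\,,\qquad 3c_v(P)\,,\\
\textstyle\sum_{P\in\Gamma}c_v(P)\,,\qquad 2c_v(P)+\tfrac32c_v(2P)
\end{gather*}
for the four non-trivial groups in turn, where $P$ is a generator in the cyclic cases. Summing over $v$ gives~\eqref{cost}.

If $S$ lies over a very general member of a family of curves covering $B_2$, restriction amounts to an extension of the function field. Therefore~\cite{LO,GMPSW}
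\beq\label{incl}
\MW(Y)\subseteq\MW(S)\,.
\eeq
The fibers of a ruling have $\chi=2$, and the lines of $\mbb P^2$ have $\chi=3$. The resulting bound $r\leq10\chi-2-\chi d$ gives the parentheses in~\eqref{table}, with $d=8$ in the last row.

\section{Geometric Bounds from F-theory}\label{sec:F}

\subsection{F-theory Vacua with $|\Gamma|\geq5$}\label{sec:large}

In this subsection $Y\to B$ is any elliptic fibration with a rational section, where $Y$ is smooth and projective of arbitrary dimension, and
\beq\label{noforms}
h^{1,0}(Y)=h^{2,0}(Y)=0\,.
\eeq
The generic fiber is not a constant curve, since that would give a 1-form. As in~\cite{HO}, we use the map to a modular curve. We study it by pulling back holomorphic forms, which avoids any analysis of singularities.

A non-trivial automorphism of an elliptic curve fixes at most four points. For $|\Gamma|\geq5$, elliptic curves with an embedding of $\Gamma$ thus have a fine moduli space. Our generic fiber is then pulled back from a universal surface $S_\Gamma\to X_\Gamma$ along a non-constant rational map $B\dashrightarrow X_\Gamma$. Hence $Y$ dominates $S_\Gamma$, and~\eqref{noforms} forces $S_\Gamma$ to be a rational elliptic surface.

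The rational elliptic surfaces with at least five torsion sections are semistable, and their Mordell-Weil groups are the finite groups $\mbb Z_5$, $\mbb Z_6$, $\mbb Z_2\times\mbb Z_4$ and $\mbb Z_3\times\mbb Z_3$~\cite{SS}. The list~\eqref{list} therefore follows from~\eqref{noforms} alone.

We now prove~\eqref{h30}. Put $k=\mbb C(X_\Gamma)$ and let $E/k$ be the generic fiber of $S_\Gamma$. By semistability, a base change of $S_\Gamma$ of degree $n\geq2$ has $\chi=n$ and carries a holomorphic 2-form, so $Y$ cannot dominate it. Thus $k$ is algebraically closed in $\mbb C(B)$, and the geometric generic fiber $Z$ of $B\dashrightarrow X_\Gamma$ is irreducible.

Independent sections $P_1,\dots,P_r$ define maps $Z\dashrightarrow E$. No non-trivial integral combination of them is constant, since it would lie in the finite group $E(k)$. As ${\rm End}(E)=\mbb Z$, the induced map ${\rm Alb}(Z)\to E^r$ is onto. Hence the 1-forms $P_i^*dz$ on $Z$ are linearly independent, where $dz$ is the invariant form on $E$.

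The fiber square $S_\Gamma\times_{X_\Gamma}S_\Gamma$ has only nodes and a trivial canonical bundle~\cite{Schoen}. Its resolution therefore has a holomorphic 3-form $\eta\wedge dz_1\wedge dz_2$, with $\eta$ a rational 1-form on $X_\Gamma$. Map $Y$ to the fiber square using $Y\dashrightarrow S_\Gamma$ on the first factor and $P_i$ on the second. The pullbacks
\beq
\eta\wedge dz\wedge P_i^*dz\,,\qquad i=1,\dots,r\,,
\eeq
are linearly independent holomorphic 3-forms on $Y$. This proves~\eqref{h30}, and with it the last row of~\eqref{table}. For the rest of this section we return to 6d vacua and assume $|\Gamma|\leq4$.

\subsection{F-theory Vacua with $T\geq1$}\label{sec:T1}

Here $B_2$ is ruled over $\mbb P^1$. The general fiber $S$ of $Y\to\mbb P^1$ is an elliptic K3 surface, because $\chi<2$ would make $Y$ uniruled. We distinguish two cases.\\

\noindent{\bf Case 1: Constant periods}

By the local Torelli theorem the family is locally trivial over an open set. Its monodromy lies in the finite group of automorphisms of $S$ that preserve $F$ and $O$, and it fixes every element of $\MW(Y)$. If it also fixed the 2-form of $S$, the global invariant cycle theorem~\cite{Deligne} would give $h^{2,0}(Y)\neq0$. So some monodromy $\gamma$ acts non-trivially on $H^{2,0}(S)$.

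If a non-trivial power of $\gamma$ acts trivially on the base of $S$, it fixes only finitely many sections, and $r=0$. Otherwise $S/\langle\gamma\rangle$ is an elliptic surface whose Mordell-Weil group contains $\MW(Y)$. It has no holomorphic 1-forms or 2-forms and is thus rational. In both situations~\eqref{ST} and~\eqref{cost} give
\beq
r\leq8-d(\Gamma)\,,
\eeq
which is stronger than~\eqref{table}.\\

\noindent{\bf Case 2: Varying periods}

K3 surfaces of Picard rank $20$ have no moduli, so a very general $S$ has $\rk{\rm NS}(S)\leq19$. It follows that
\beq\label{17}
r\leq17-\varrho\leq17-2d(\Gamma)\,.
\eeq
This is the bound~\eqref{table} for non-trivial $\Gamma$, and it remains to exclude $r=17$.

Elliptic K3 surfaces of rank $17$ do move in families, parametrized by modular and Shimura curves~\cite{Elkies}. We show in Appendix~\ref{app:17} that none of these families has a Calabi-Yau total space. The idea is as follows. Let $2N$ be the absolute value of the determinant of ${\rm NS}(S)$. The absence of reducible fibers requires $N\geq163$. On the other hand, $h^{3,0}(Y)=1$ bounds the area of the moduli curve, which leaves only $N=192$ in that range. A refinement of the first estimate excludes this value. The $T\geq1$ column of~\eqref{table} follows.

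\subsection{F-theory Vacua with $T=0$}\label{sec:T0}

Let $B_2=\mbb P^2$. If $(f,g)$ vanishes to order at least $(4,6)$ at a point, we blow that point up, as in~\cite{LO}. This gives a vacuum with $T=1$ and the same Mordell-Weil group. We may thus assume that no such point exists.

Suppose next that $(f,g)$ vanishes to order at least $(2,3)$ along an irreducible curve $\Sigma$ of degree at least two. On a general tangent line to $\Sigma$, the Weierstrass equation can be reduced exactly once, at the point of tangency, so that $\chi=2$. These lines cover $\mbb P^2$. Hence $r\leq18-2d(\Gamma)$, which implies~\eqref{table} for non-trivial $\Gamma$.

If $r\geq17$ in this situation, then~\eqref{ST} for a general line gives $4\deg\Sigma\leq\varrho\leq11$, so $\Sigma$ is a smooth conic $\{s=0\}$. On the double cover $\mbb P^1\times\mbb P^1\to\mbb P^2$ branched along $\Sigma$, the form $s$ becomes a square. The pulled-back fibration thus has Weierstrass coefficients $f/s^2$ and $g/s^3$, of bidegrees $(8,8)$ and $(12,12)$. Its total space dominates $Y$ and so carries a holomorphic 3-form. It is therefore a vacuum with $T=1$ and rank at least $17$, contradicting section~\ref{sec:T1}.

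In the remaining case, with no such point and no such curve, we will prove
\beq\label{32}
2r+\varrho\leq32\,,
\eeq
where $\varrho$ refers to a general line. Since $\varrho\geq3d(\Gamma)$, this gives the $T=0$ column of~\eqref{table}.\\

\noindent{\bf The pencil}

Only finitely many lines lie in $\{\Delta=0\}$ or contain a point at which the restriction of $(f,g)$ has order at least $(4,6)$. Indeed, infinitely many such lines with the same point would make it a $(4,6)$ point of $\mbb P^2$. If instead the point moves along a curve, the general such line must be a simple tangent to that curve, and the orders along the curve are at least $(2,3)$. Both possibilities have been excluded.

Take the pencil of lines through a general point $o$. It gives a family $\mathcal X\to\mbb P^1$ of Weierstrass surfaces with $\chi=3$, all of which have at most ADE singularities. After a suitable Galois base change $C\to\mbb P^1$ of degree $m$, their minimal resolutions $S_t$ form a smooth family $\mathcal S\to C$ of compact complex surfaces~\cite{Slodowy}. We choose $C$ so that the fiber components of the general $S_t$ have no monodromy.

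Write $(u,v)=-u\cdot v$ on $H^2(S_t,\mbb R)$, and let $\Phi_t\supseteq\Phi_0$ be the root system of $S_t$. We call the roots in $\Phi_0$ {\it generic} and the others {\it special}. Let $\Lambda_0$ be the span of $\Phi_0$. Let $\Lambda_1$ be the span of the classes of $\MW(Y)$, projected orthogonally to $O$, $F$ and $\Lambda_0$. Then
\beq
H^2(S_t,\mbb R)=\langle O,F\rangle\oplus\Lambda\oplus V\,,\quad \Lambda=\Lambda_0\oplus\Lambda_1\,,
\eeq
is an orthogonal decomposition. The form $(\,,)$ is positive definite on $\Lambda$, and $\dim V=32-r-\varrho$.

Each root $\alpha$ has a period $\varpi_\alpha=\int_\alpha\Omega$, where $\Omega$ generates the relative canonical bundle near the elliptic fiber containing $\alpha$. The periods are linear coordinates on the Weyl cover of the versal deformation of the singularity~\cite{Slodowy,Looijenga}. In particular, $\varpi_\alpha$ vanishes identically on $C$ exactly when $\alpha$ is generic.

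For a special root we let $\nu_\alpha>0$ be the vanishing order of $\varpi_\alpha$ at $t$. For a generic root we set $\nu_\alpha=-e_\alpha$, where $e_\alpha$ is the degree of the relative canonical bundle along the corresponding curve of singular points, which is a copy of $C$. For an even function $h$ we define
\beq
\langle h\rangle=\frac1m\sum_{\{\pm\alpha\}}\nu_\alpha\,h(\alpha)\,,
\eeq
where the sum runs once over the generic roots and over the special roots of all the $S_t$.\\

\noindent{\bf Two inputs}

In Appendix~\ref{app:sum} we prove, for all $v\in\Lambda$, the sum rules
\begin{gather}
\langle1\rangle=306\,,\qquad\langle(\alpha,v)^2\rangle=18\,(v,v)\,,\nonumber\\
\langle(\alpha,v)^4\rangle=3\,(v,v)^2\,.\label{sum}
\end{gather}
Let $\alpha_0$ and $\alpha_1$ be the projections of $\alpha$ to $\Lambda_0$ and $\Lambda_1$. For a real constant $c$ put
\beq\label{A}
A(\alpha)=\tfrac12|\alpha_0|^2+c\,|\alpha_1|^2\,.
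\eeq
Then $1-A$ vanishes on the generic roots, which are the only ones that can have negative weight. In Appendix~\ref{app:mono} we show that the monodromy of $V$ requires enough special roots to ensure
\beq\label{lower}
\langle(1-A)^2\rangle\geq34-r-\varrho\,.
\eeq

\noindent{\bf The bound}

Write $A(\alpha)=(\alpha,a\alpha)$ with $a$ a symmetric operator on $\Lambda$. Polarizing~\eqref{sum} gives
\beq
\langle A\rangle=18\,{\rm tr}\,a\,,\qquad\langle A^2\rangle=({\rm tr}\,a)^2+2\,{\rm tr}\,a^2\,,
\eeq
where ${\rm tr}\,a=\varrho/2+cr$ and ${\rm tr}\,a^2=\varrho/4+c^2r$. With the choice $c=(18-\varrho/2)/(r+2)$ we find
\beq
\langle(1-A)^2\rangle=\frac{(36-\varrho)^2}{2(r+2)}+\frac\varrho2-18\,.
\eeq
Inserting this in~\eqref{lower} and multiplying by $2(r+2)$, we obtain
\beq
(34-r-\varrho)\,(32-2r-\varrho)\geq0\,.
\eeq
The first factor is positive, because $r+\varrho\leq28$ by~\eqref{ST}. This proves~\eqref{32} and completes the derivation of~\eqref{table}.

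\section{Supergravity Views on the Bounds}\label{sec:phys}

The remarks in this section are not used in the proofs.

Consider first a $T=0$ model whose only singularities are $H_{\rm ch}$ nodes carrying charged hypermultiplets. The special roots then come from the nodes and from the tangent lines to the discriminant. The last two rules in~\eqref{sum} become the mixed and the pure abelian anomaly equations~\cite{Park}. By~\eqref{euler}, the tangent lines contribute $34-r+h^{2,1}$ to $\langle1\rangle$, where $h^{2,1}$ refers to a small resolution. The first rule thus becomes the gravitational anomaly equation
\beq
H_{\rm ch}+(h^{2,1}+1)-r=273\,.
\eeq
For purely abelian spectra, Park and Taylor~\cite{PT} used these equations to bound $r$ by $17$, and our use of a square in~\eqref{lower} follows their idea.

Non-abelian vector multiplets enter the anomalies with the opposite sign and could spoil such an argument. The choice~\eqref{A} removes them. As a check on their weight, take $SU(2)$ on a line, with its $22$ doublets. Here $e_\alpha=2m$, and for $v$ a root the last two sum rules read $44-2\cdot4=36$ and $44-2\cdot16=12$, as required.

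For $T\geq1$, the value $16$ was suggested by the rank of the ten-dimensional heterotic current algebra~\cite{LW}. It was pointed out in~\cite{LO} that Kaluza-Klein $U(1)$s might raise it. The sum $r+\varrho$ can indeed exceed $16$: the fiber squares of section~\ref{sec:App} have $r=1$ and $\varrho\geq16$. The bound~\eqref{16} shows that the abelian rank alone never does. We do not know a worldsheet explanation of this fact.

\section{Discussion and Applications}\label{sec:App}

We have refined the list~\eqref{list} to the joint bounds~\eqref{table} on the 1-form and the abelian gauge sectors. We close with consequences and open points, ordered by the spacetime dimension $D$.

\subsection{\uppercase{Sharpness $(D=6)$}}

For each of the four groups with $|\Gamma|\geq5$, the fiber square $S_\Gamma\times_{X_\Gamma}S_\Gamma$ has a projective Calabi-Yau resolution~\cite{Schoen}. It is elliptically fibered over $S_\Gamma$, with $T=9$ and torsion $\Gamma$, and the diagonal is a section of infinite order. The maximal rank for these groups is therefore exactly one.

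We do not claim that the other rows of~\eqref{table} are sharp. In view of~\cite{Burek}, the maximal Mordell-Weil rank of an elliptic Calabi-Yau three-fold lies between $12$ and $16$. Our bounds concern geometric F-theory vacua, and we make no claim about general supergravity theories.

\subsection{\uppercase{Compactification $(D\leq4)$}}

Section~\ref{sec:large} uses only~\eqref{noforms}. The list~\eqref{list} thus holds for every elliptic Calabi-Yau $n$-fold with $n\geq3$ and $h^{p,0}=0$ for $0<p<n$, whatever its base. For four-folds this was argued in~\cite{HO} from the existence of crepant resolutions, and in~\cite{LO} from the birational structure of the base. Neither input is needed here.

For $n\geq4$ one also has $h^{3,0}=0$, and~\eqref{h30} gives
\beq
|\Gamma|\geq5\quad\Longrightarrow\quad r=0\,.
\eeq
A 4d or 2d vacuum with even one geometric $U(1)$ factor can therefore only have $\Gamma$ trivial or equal to $\mbb Z_2$, $\mbb Z_3$, $\mbb Z_4$ or $\mbb Z_2\times\mbb Z_2$. Abelian factors that arise from flux breaking are not constrained by this statement.

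\appendix

\section{Inconsistency of Rank 17}\label{app:17}

Suppose that $r=17$ in Case 2 of section~\ref{sec:T1}. Then $\varrho=0$, the lattice ${\rm NS}(S)$ has rank $19$, and the monodromy acts trivially on it. Equip the even unimodular lattice $I=\langle O,F\rangle^\perp\subset H^2(S,\mbb Z)$ with the quadratic form $Q(x)=-x\cdot x/2$. It contains $M=I\cap{\rm NS}(S)$, which is positive definite of rank $17$, and the transcendental lattice $\mathcal T=M^\perp$ of rank $3$. Both have determinant $\pm2N$. Since $\varrho=0$, no vector of $M$ has $Q=1$.\\

\noindent{\bf Step 1: A lower bound on $N$}

The lattice $\mathcal T\oplus E_8$, with $Q$ positive on $E_8$, has intersection form of signature $(2,9)$. Bruinier and Kuss~\cite{BK} attach to it a vector-valued Eisenstein series $\mathcal E$ of weight $11/2$, which transforms dually to the theta series $\Theta$ of the cosets of $M$ in $M^*$. The constant term of $\mathcal E$ is $1$ in the zero component and $0$ in the others. All its other coefficients are non-positive. The coefficient of $q$ in the zero component is $-\kappa$, where
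\beq
\kappa=\frac{(2\pi)^{11/2}}{\Gamma(11/2)\sqrt{2N}}\prod_p\delta_p\,,
\eeq
and $\delta_p$ is the $p$-adic density of solutions of $Q=1$ in $\mathcal T\oplus E_8$.

The density of $Q=n$ in $E_8$ is $(1-p^{-4})\sum_{j=0}^{v_p(n)}p^{-3j}$. Hence $\delta_p=(1-p^{-4})\sigma_p$, with
\beq\label{sigma}
\sigma_p=\int_{\mathcal T\otimes\mbb Z_p}\ \sum_{j=0}^{v_p(1-Q(x))}p^{-3j}\,dx\ \geq1\,,
\eeq
where the Haar measure has total mass one. Using $\zeta(4)=\pi^4/90$, we get $\kappa=\frac{2048\pi}{21\sqrt N}\prod_p\sigma_p$.

The pairing of $\mathcal E$ with $\Theta$ is a modular form of weight $14$ for ${\rm SL}(2,\mbb Z)$ with constant term $1$. It must equal $E_{14}=1-24q-\cdots$. As $M$ has no vector with $Q=1$, every contribution to the coefficient of $q$ is non-positive. Thus $\kappa\leq24$, that is,
\beq\label{Nlow}
\sqrt N\geq\frac{256\pi}{63}\prod_p\sigma_p>12.765\prod_p\sigma_p\,.
\eeq
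In particular $N\geq163$.\\

\noindent{\bf Step 2: An upper bound on the area}

Let $\mathcal H$ be the component of the period domain of $\mathcal T$ that contains our periods. It is a hyperbolic plane. Let $\mathcal G$ be the group of isometries of $I$ that fix $M$ pointwise and preserve $\mathcal H$. The period map from an open subset of $\mbb P^1$ to $\mathcal G\backslash\mathcal H$ is dominant.

On $\mathcal H$ the Hodge line bundle is the cotangent bundle, and its Chern form is the area form divided by $2\pi$. The degree of the direct image of $\omega_{Y/\mbb P^1}$ is the integral of this Chern form plus non-negative terms from the singular fibers~\cite{Fujita}. That degree equals $2$, because $h^{3,0}(Y)=1$. Hence\footnote{For the lattices $\mathcal T=U\oplus\langle2N\rangle$, a restriction of this kind was obtained in~\cite{DHNT}.}
\beq\label{area}
{\rm area}(\mathcal G\backslash\mathcal H)\leq4\pi\,.
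\eeq

We describe $\mathcal G$ with Clifford algebras, as in~\cite{MP}. Since $I$ is unimodular, each isometry of $I$ has the form $x\mapsto\pm uxu^{-1}$ for a homogeneous unit $u\in{\rm Cl}(I)$, the sign being the parity of $u$~\cite{Bass}. For an element of $\mathcal G$, the unit $u$ graded-commutes with $M$. It thus lies in ${\rm Cl}(\mathcal T_{\mbb Q})\cap{\rm Cl}(I)={\rm Cl}(\mathcal T)$. Its spinor norm is $\pm1$, and it is $+1$ because $\mathcal H$ is preserved.

The even part $\mathcal O$ of ${\rm Cl}(\mathcal T)$ is an order of reduced discriminant $N$ in an indefinite quaternion algebra, and on it the spinor norm is the reduced norm~\cite{Voight}. Let $\mathcal O^1$ be its group of units of norm one. Put $\epsilon=2$ if ${\rm Cl}(\mathcal T)$ has an odd unit of norm one, and $\epsilon=1$ otherwise. Then~\eqref{area} gives ${\rm area}(\mathcal O^1\backslash\mathcal H)\leq4\pi\epsilon$.

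The area formula for maximal orders, together with strong approximation and the formula for local unit indices~\cite{Voight}, yields
\beq
{\rm area}(\mathcal O^1\backslash\mathcal H)=\frac\pi3\prod_{p^e\|N}\phi_p\,,\quad\phi_p=\frac{p^e\lambda_p}{i_p}\in\mbb Z\,.
\eeq
Here $i_p=[\mbb Z_p^\times:{\rm nrd}\,\mathcal O_p^\times]$. The factor $\lambda_p$ equals $1+p^{-1}$, $1-p^{-1}$ or $1-p^{-2}$ according to whether $\mathcal O_p$ modulo its radical is $\mbb F_p\times\mbb F_p$, $\mbb F_{p^2}$ or $\mbb F_p$. In the first two cases $i_p=1$. The third case requires $e\geq2$. Since squares are norms, $i_p\leq2$ for odd $p$ and $i_2\leq4$. We have shown that
\beq\label{phi}
\prod_p\phi_p\leq12\,\epsilon\,.
\eeq

\noindent{\bf Step 3: The case $\epsilon=2$, $i_2=4$}

If $Q$ were even on all of $\mathcal T$, then ${\rm Cl}(\mathcal T)/2$ would be an exterior algebra, which has no odd units. So $Q$ takes odd values. For any $x\in\mathcal T\otimes\mbb Z_2$ with $Q(x)$ odd, the odd unit of norm one lies in $x\,\mathcal O_2^\times$. As $i_2=4$, it follows that $Q(x)\equiv1$ mod $8$.

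Fix such an $x$. If $(x,y)$ were odd for some $y$, then $Q(x+2y)\equiv3$ mod $4$, which is impossible. So $x$ splits off orthogonally. For $y\perp x$, the value $Q(x+2y)$ shows that $Q(y)$ is even, and then $Q(x+y)$ shows that $8$ divides $Q(y)$. We conclude that $64$ divides $N$, and that $Q\equiv1$ mod $8$ on half of $\mathcal T\otimes\mbb Z_2$.\\

\noindent{\bf Step 4: Enumeration}

For odd $p$ we have $\phi_p\geq p-1$ if $e=1$, and $\phi_p\geq p^{e-2}(p^2-1)/2$ if $e\geq2$. Write $N=2^eN'$ with $N'$ odd, and let $\phi'$ be the product of the $\phi_p$ over odd $p$. These estimates give
\beq
\begin{array}{|c||c|c|c|c|c|c|}\hline
\phi'\leq&1&3&6&8&12&24\\ \hline
N'\leq&~1~&~3~&~9~&15&27&75\\ \hline
\end{array}\,.
\eeq
If $3$ does not divide $\phi_2$, then $\phi_2\in\{1,2,4,8,16\}$ and $2^e\leq2\phi_2$. By~\eqref{phi}, $N$ is at most $150$, $108$, $72$, $48$ or $32$, respectively.

Otherwise $\phi_2\in\{3,6,12,24\}$ and $2^e\leq4i_2\phi_2/3$. For $i_2\leq2$, this bounds $N$ by $120$, $144$, $96$ or $64$. For $i_2=4$ and $\epsilon=1$ we have $\phi_2\leq12$, and $N$ is at most $144$, $96$ or $64$. All of these contradict Step 1.

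We are thus in the situation of Step 3, so that $2^e\geq64$, $\phi_2\geq12$ and $\phi'\leq2$. This leaves $N\in\{64,128,192\}$, and Step 1 forces $N=192$ with $\phi_3=2$. The latter means that $Q$ mod $3$ is an anisotropic binary form plus a zero form. Hence $Q\equiv1$ mod $3$ on $4/9$ of $\mathcal T\otimes\mbb Z_3$. From~\eqref{sigma} we obtain
\beq
\sigma_2\geq1+\tfrac12\left(\tfrac18+\tfrac1{64}\right)>1.07\,,\quad\sigma_3\geq1+\tfrac4{243}>1.016\,.
\eeq
Then~\eqref{Nlow} gives $\sqrt N>13.87$, whereas $\sqrt{192}<13.86$. This contradiction excludes $r=17$.

\section{Derivation of the Sum Rules}\label{app:sum}

We compare the cubic intersection form of $\mathcal S$ with its image under translations. In field theory, the corresponding relation between Mordell-Weil shifts and anomaly equations was observed in~\cite{GKK}.

Let $\pi:\mathcal S\to\mathcal B$ be the elliptic fibration over the ruled surface $\mathcal B\to C$ formed by the lines of the pencil. Let $H$ be the pullback to $\mathcal B$ of the line class, so that $H^2=m$. We identify the cohomologies of nearby surfaces $S_t$ by parallel transport.

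An {\it affine root} is a class $\beta=\alpha+nF$ with $\alpha\in\Phi_t$ and $n\in\mbb Z$. It is positive if it is effective, and we set $\nu_\beta=\nu_\alpha$. As before, generic roots are counted once. For certain operations $\gamma$, acting on divisor classes $D$ of $\mathcal S$ and on affine roots, we will prove
\beq\label{wall}
(\gamma D)^3=D^3-\sum_{\beta>0,\ \gamma\beta<0}\nu_\beta\,(\beta\cdot D)^3\,.
\eeq
These operations preserve $\nu$ and the pairing $\beta\cdot D$, and the summand is odd in $\beta$. The identity therefore passes to compositions.\\

\noindent{\bf Step 1: Flops}

Let $R\subset S_t$ be a fiber component whose class is a special affine root. It contracts to the singularity $xy=z^2-\tau^{2\nu_R}$, where $\tau$ is a local coordinate on $C$. Flopping $R$ gives another smooth family of minimal elliptic surfaces over $\mathcal B$. The class $R$ is the only positive root that becomes negative, and $D^3$ changes by $-\nu_R(R\cdot D)^3$~\cite{BR,Reid,Friedman}.\\

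\noindent{\bf Step 2: Translations}

Let $P\in\MW(Y)$ meet the identity component of every fiber of the general $S_t$, and let $v\in\Lambda_1$ be its projection. Translation by $P$ acts trivially on $F^\perp/F$ and sends $O$ to $P$. Being an isometry, it therefore obeys
\beq\label{eichler}
\gamma O\equiv O+v~~{\rm mod}~F\,,\qquad\gamma\beta=\beta-(\beta\cdot v)F
\eeq
for all $\beta\perp F$.

Regard $\gamma$ as a birational map from $\mathcal S$ to a second copy of $\mathcal S$. It is an isomorphism on the general $S_t$, so it preserves the positive generic roots. If it sends some positive root to a negative one, it does so for a simple root, which must be a special fiber component. Flopping that component reduces the number of such roots by one.

After finitely many flops no such root is left. Locally over $\mathcal B$, the strict transform of a relatively ample divisor is then positive on all fiber components, and hence relatively ample. The remaining map, which is an isomorphism in codimension one, is thus an isomorphism. Step 1 now gives~\eqref{wall}.\\

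\noindent{\bf Step 3: Reflections}

Let $\beta$ be a component of a reducible fiber of the general $S_t$. It sweeps out a divisor $\mathcal R$, and we define $\gamma D=D+(\beta\cdot D)\mathcal R$.

If $\beta$ becomes reducible in some $S_t$, it has a component $R$ with $\beta\cdot R<0$. This $R$ is special, since distinct simple generic roots intersect non-negatively. Flopping $R$ lowers the height of $\beta$. By Step 1, the identity~\eqref{wall} holds on one model if and only if it holds on a flopped one. We may therefore assume that $\mathcal R\to C$ is a $\mbb P^1$-bundle.

Write $K=K_{\mathcal R/C}$, so that $K^2=0$ and $K\cdot\beta=-2$. Adjunction gives $\mathcal R|_{\mathcal R}\equiv K-e_\beta\beta$. With $k=\beta\cdot D$, we have $D|_{\mathcal R}\equiv-\frac k2K+l\beta$ for some $l$. Hence
\beq
D^2\mathcal R=2kl\,,\quad D\mathcal R^2=-ke_\beta-2l\,,\quad\mathcal R^3=4e_\beta\,,
\eeq
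and $(D+k\mathcal R)^3=D^3+e_\beta k^3$. This is~\eqref{wall}, because $\beta$ is now the only positive root that changes sign.

These reflections generate the affine Weyl group of $\Phi_0$. The product of the reflections in $\alpha$ and $F-\alpha$ obeys~\eqref{eichler} with $v=-\alpha$. Combined with Step 2, we obtain an operation $\gamma_v$ obeying~\eqref{wall} and~\eqref{eichler} for every $v$ in a lattice of full rank in $\Lambda$.\\

\noindent{\bf Step 4: The second and fourth moments}

For rational $v\in\Lambda$, let $D_v$ be the divisor class that restricts to $v$ on $S_t$ and is numerically trivial on the zero section $O$. Define $b(v,w)=-\pi_*(D_v\cdot D_w)$. Its degree on a fiber of $\mathcal B\to C$ is $(v,w)$.

The part of $\mathcal S$ over the base point $o$ is $E_o\times C$, with $E_o$ the smooth elliptic fiber at $o$. All sections are constant there, so $D_v$ restricts numerically to a multiple of $E_o$. Hence $b(v,w)$ has degree zero on $\{o\}\times C$, which fixes
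\beq
b(v,w)=(v,w)\,H\,.
\eeq

The operations $\gamma_v$ fix pullbacks from $\mathcal B$ and preserve the pairing $\pi_*(D\cdot D')$. Together with~\eqref{eichler}, this determines
\begin{align}
\gamma_vO&=O+D_v+\tfrac12\pi^*b(v,v)\,,\nonumber\\
\gamma_vD_w&=D_w+\pi^*b(v,w)\,.
\end{align}
For a root $\alpha$ with $k=\alpha\cdot v\geq0$, exactly $k$ positive affine roots $\alpha+nF$ become negative, and none of the form $-\alpha+nF$. Taking $D=D_w$ in~\eqref{wall} thus gives
\beq
\sum_{\{\pm\alpha\}}\nu_\alpha(\alpha,v)(\alpha,w)^3=3\,b(v,w)\cdot b(w,w)\,.
\eeq
Both sides are polynomial in $v$ and $w$, so this is the last rule in~\eqref{sum}.

Next, polarize~\eqref{wall} and evaluate it on $(O,O,D_w)$. We have $(\alpha+nF)\cdot O=n$, and $n$ runs from $0$ to $k-1$ or from $1$ to $k$. In both cases the term of $\sum n^2$ linear in $k$ is $k/6$. On the other side, the term linear in $v$ is $O^2\cdot\pi^*b(v,w)=-3H\cdot b(v,w)$. Comparing the two gives the second rule,
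\beq
\sum_{\{\pm\alpha\}}\nu_\alpha(\alpha,v)(\alpha,w)=18\,H\cdot b(v,w)\,.
\eeq

\noindent{\bf Step 5: The total weight}

Let $\mathcal V\to\mbb P^1$ be the vector bundle of pairs of forms of degrees $12$ and $18$ on the lines of the pencil. On the open set of pairs that define at most ADE singularities, the singular surfaces form a divisor $\mathcal D$. Locally, $\mathcal D$ is the pullback of the discriminants of the versal deformations.

The pair $(f,g)$ is a section of $\mathcal V$. The degree of $\mathcal O(\mathcal D)$ along a section is independent of the section, since ${\rm Pic}\,\mathcal V={\rm Pic}\,\mbb P^1$. For general $(f,g)$ it counts the tangent lines through $o$ to a curve of degree $36$ whose only singularities are $216$ cusps. By Pl\"ucker's formula it equals $36\cdot35-3\cdot216=612$.

We now compute the degree for the given $(f,g)$, pulled back to $C$. Near each point of the section, pass to the Weyl cover, on which $\mathcal D$ has the equation $\prod_{\{\pm\alpha\}}\varpi_\alpha^2=0$. A special factor restricts to a non-zero function on $C$ and contributes $2\nu_\alpha$.

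A generic factor vanishes along $C$. On overlaps, its local representatives $\varpi_\alpha$ differ by units, which restrict on $C$ to the ratios of the local generators $\Omega$ at the singular point. They thus define the dual of the relative canonical bundle along the curve of singular points, and the factor contributes $-2e_\alpha=2\nu_\alpha$. Altogether $2\sum\nu_\alpha=612\,m$, which is the first rule in~\eqref{sum}.

\section{The Monodromy Estimate}\label{app:mono}

The spaces $V$ form a local system on an open set $j:U\hookrightarrow\mbb P^1$ of the original pencil. For $p\notin U$, let $w_p$ be the local monodromy and let $\mu_p$ be the rank of $w_p-1$ on $V$. We prove~\eqref{lower} by showing
\beq\label{two}
\langle(1-A)^2\rangle\geq\frac12\sum_p\mu_p\geq\dim V+2\,.
\eeq

\noindent{\bf Step 1: The global inequality}

Choose $Y$ to be a projective resolution of $\mathcal X$ that is an isomorphism over the smooth locus and is minimal on the fibers over $U$. A monodromy-invariant class on $S_t$ extends to $Y$~\cite{Deligne}. By~\eqref{hodge} it is a combination of divisor classes, and so lies in $\langle O,F\rangle\oplus\Lambda$. The self-dual local system $V$ thus has neither invariants nor coinvariants, and the Euler characteristic of $j_*V$ gives
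\beq\label{euler}
\sum_p\mu_p=2\dim V+h^1(\mbb P^1,j_*V)\,.
\eeq

We need $h^1\geq4$. By the decomposition theorem over a curve~\cite{Zucker}, $H^3(Y)$ maps onto $H^1(\mbb P^1,j_*V)$. The smooth fibers have no odd cohomology, and the constant summands of $H^2(S_t)$ contribute no $H^1$. The kernel therefore consists of classes supported on the special fibers and on the exceptional divisors, the latter accounting for $\Lambda_0$.

Such classes are Gysin images of $H^1$ of the resolved components~\cite{Deligne}, and the Weierstrass surfaces themselves have $H^1=0$. The kernel is thus of Hodge type $(2,1)+(1,2)$ and is supported on the exceptional locus.

Now $Y$ contains the divisor $E_o\times\mbb P^1$ over $o$, which is disjoint from the exceptional locus. For $\xi,\xi'\in H_1(E_o)$ one has $(\xi\times\mbb P^1)\cdot(\xi'\times\mbb P^1)=-\xi\cdot\xi'$. These cycles and $H^{3,0}\oplus H^{0,3}$ span a four-dimensional subspace of $H^3(Y,\mbb C)$ that is non-degenerate and orthogonal to the kernel. It therefore injects into $H^1(\mbb P^1,j_*V)\otimes\mbb C$, which proves the second inequality in~\eqref{two}.\\

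\noindent{\bf Step 2: Counting walls}

Fix $t\in C$ over $p$, with ramification index $e$ and local coordinate $\tau$. The monodromy $w=w_p$ lies in the Weyl group of $\Phi_t$~\cite{Slodowy}. It preserves the set $\Phi_0^+$ of effective generic roots and fixes $\Lambda_1$. The pointwise stabilizer of a subspace in a Weyl group is generated by reflections. Hence $w$ lies in the Weyl group of
\beq
\Phi'=\{\alpha\in\Phi_t:\alpha_1=0\}\supseteq\Phi_0\,.
\eeq

Let $\mathfrak h\subset V$ be the orthogonal complement of $\Phi_0$ in the real span of $\Phi'$. Then $\mu_p$ is the rank of $w-1$ on $\mathfrak h$. For $\alpha\in\Phi'$, the projection $\bar\alpha$ to $\mathfrak h$ obeys
\beq\label{bar}
1-A(\alpha)=\tfrac12|\bar\alpha|^2\,.
\eeq
We call the hyperplanes $\bar\alpha^\perp\subset\mathfrak h$, for special $\alpha\in\Phi'$, the {\it walls}.

Choose $\Omega$ to be pulled back from $\mathcal X$. The periods vanish on $\Phi_0$, so there is a holomorphic map $\varphi(\tau)\in\mathfrak h\otimes\mbb C$ with $\varpi_\alpha=(\bar\alpha,\varphi)$ for $\alpha\in\Phi'$. Up to replacing $w$ by its inverse, $\varphi(e^{2\pi i/e}\tau)=w\varphi(\tau)$. All roots that define the same wall $W$ have proportional periods, and hence a common order $\nu_W$.

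As $\tau$ runs around a small circle, ${\rm Re}\,\varphi$ crosses $W$ exactly $2\nu_W$ times. By equivariance, an arc of angle $2\pi/e$ accounts for $\frac2e\sum_W\nu_W$ crossings. We choose the arc so that it leads from a point $x$ on no wall to $wx$.

Declare a root of $\Phi'$ positive if it lies in $\Phi_0^+$ or pairs positively with $x$. Any Weyl group element $w$ is a product of reflections in the positive roots that $w^{-1}$ makes negative. Here all such roots define walls that separate $x$ from $wx$. So $w$ fixes the intersection of the crossed walls pointwise, and
\beq\label{cross}
\mu_p\leq\frac2e\sum_W\nu_W\,.
\eeq

\noindent{\bf Step 3: The weight of a wall}

We claim that the pairs $\pm\alpha$ defining a given wall $W$ satisfy
\beq\label{four}
\sum|\bar\alpha|^4\geq4\,.
\eeq
Together with $\Phi_0$, these roots form a root system of rank $\varrho+1$. Exactly one of its irreducible components, $\Psi$, is not contained in $\Phi_0$. The subsystem $\Psi\cap\Phi_0$ has corank one in $\Psi$, and the unit normal $u$ of $W$ lies in the span of $\Psi$. If $h$ is the Coxeter number of $\Psi$, then
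\beq
\sum|\bar\alpha|^2=\sum_{\{\pm\alpha\}\subset\Psi}(\alpha,u)^2=h\,.
\eeq

The number of pairs in $\Psi\setminus\Phi_0$ is at most $h^2/4$. For $A_{h-1}$ it equals $i(h-i)$ for some $i$. For $D_n$ it is at most $n(n-1)-(n-1)=h^2/4$. For $E_6$, $E_7$ and $E_8$, even the total numbers of pairs, $36$, $63$ and $120$, do not exceed $h^2/4$. The Cauchy-Schwarz inequality now gives~\eqref{four}.

By~\eqref{bar}, \eqref{cross} and~\eqref{four}, the special roots of $S_t$ satisfy
\beq
\sum_{\{\pm\alpha\}}\nu_\alpha(1-A(\alpha))^2\geq\sum_W\nu_W\geq\frac e2\,\mu_p\,.
\eeq
There are $m/e$ points of $C$ over $p$, and the generic roots contribute zero. Summing over $p$ proves the first inequality in~\eqref{two}.

\end{document}
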